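\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cone}{Cone}
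\DeclareMathOperator{\divisor}{div}

\title[Connectedness of the moduli of normal surfaces]{Connectedness of the Moduli of Normal Surfaces of Irregularity Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14J10, secondary: 14C05, 14H30, 14H51}

\begin{document}

\begin{abstract}
By degenerating to cones and deforming branched covers of curves, we classify normal projective surfaces of irregularity zero up to deformation through such surfaces: in every characteristic there is one class for each geometric genus $p_g \neq 1$, and there are two classes for $p_g = 1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field, and write $\cN_p$ for the moduli problem of normal, connected, projective surfaces $X$ over $k$ with
\[
  q(X) = h^1(X,\OO_X) = 0 \qquad\text{and}\qquad p_g(X) = h^2(X,\OO_X) = p.
\]
Both numbers are computed on $X$ itself, not on a resolution, and normality is the only restriction on the singularities. A family in $\cN_p$ is a flat projective morphism to a $k$-scheme of finite type whose closed fibers are such surfaces. The \emph{connected components} of $\cN_p$ are the classes of the equivalence relation generated by being fibers of a family with connected base.

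In dimension one, normal means smooth, and the genus is the only deformation invariant \cite{DM69}. Nothing similar holds for smooth surfaces: even the diffeomorphism type fails to determine the deformation class \cite{Man01, CW07}. If arbitrary fibers are allowed, Hartshorne's theorem joins any two subschemes of $\PP^N$ with the same Hilbert polynomial, though in general by way of non-reduced schemes \cite{Har66}. Catanese showed that arbitrary flat deformations and birational maps together identify all varieties of a given dimension, while infinitely many classes of surfaces remain if the fibers must have canonical singularities \cite{Cat07}. Normal singularities lie between these extremes. They are known to join some distinct deformation classes, as in Pinkham's example of a cone that is a limit of both $\PP^2$ and $\PP^1 \times \PP^1$ \cite{Pin74}, but to our knowledge the resulting classes have not been determined. We determine them for $q = 0$.

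\begin{theorem} \label{thm:main}
For every $p \geq 0$ with $p \neq 1$, $\cN_p$ is connected. For $p = 1$ there are exactly two connected components: the surfaces with $\omega_X \cong \OO_X$, and all the others.
\end{theorem}

Thus a fake projective plane is joined to $\PP^2$, and a smooth quintic surface is joined to an elliptic surface, but a K3 surface is not joined to its blowup at a point. Over $\CC$, the condition $q=0$ is automatically preserved in families of normal surfaces, and for $q > 0$ there can be infinitely many components with the same $q$ and $p_g$ (Proposition \ref{prop:irregular}).

We deduce Theorem \ref{thm:main} from a polarized statement. It says that, after a Veronese re-embedding, Hartshorne's theorem holds inside the locus of normal surfaces with $q = 0$.

\begin{theorem} \label{thm:polarized}
Let $X$ and $X'$ be normal, connected, projective surfaces with $q = 0$, and let $H$ and $H'$ be ample line bundles on them with the same Hilbert polynomial. For some $n \geq 1$, $(X,H^n)$ and $(X',H'^n)$ are joined by a chain of flat polarized families of normal surfaces with $q = 0$. Every fiber may be taken to be $X$, $X'$, or a cone over a smooth curve.
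\end{theorem}

Roughly, we replace $X$ by the cone over a hyperplane section $C$. The cone moves flatly as long as the line bundle $M = \omega_X|_C$ deforms with $C$ and keeps exactly $p_g(X)$ sections. We have no control over the space of such $(C,M)$. However, a second degeneration lets us pass to branched covers of $C$. A suitable cover deforms to a complete intersection in a projective bundle whose construction does not involve the sections of $M$, and these complete intersections form one irreducible family.

Several of our tools are borrowed. The degeneration to a cone is Pinkham's \cite[(7.7)]{Pin74}, and deformations of a cone are compared with those of its hypersurface sections in \cite{CLM95}. The equations that deform a cyclic cover to a complete intersection are a variant of Mori's \cite[Example 4.3]{Mor75}. To connect covers in arbitrary characteristic, we vary a subalgebra of finite colength inside a fixed normalization. That technique goes back to Ishii \cite{Ish80}, and Bozlee used it to prove that the stack of reduced curves is connected \cite{Boz24}.

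\section{Background: cones and covers}

From now on, a \emph{curve} is smooth, connected, and projective, a \emph{surface} is connected and projective, and a \emph{variety} is integral. Fibers are taken over $k$-points unless we say otherwise. For a vector bundle $V$ we write $\Tot(V)$ for its total space and $\PP(V) = \Proj \Sym V$. In this section we first translate questions about surfaces into questions about line bundles on curves, and then study the branched covers of a fixed curve.

\begin{definition}
A \emph{polarized surface} $(X,H)$ is a normal surface $X$ with $q(X) = 0$ together with an ample line bundle $H$. We write $\sim$ for the equivalence relation generated by being fibers of a flat projective family of polarized surfaces over a connected $k$-scheme of finite type. Here the polarizations must come from one line bundle on the total space.
\end{definition}

The relation $\sim$ is preserved when both polarizations are raised to the same positive power. By Riemann--Roch, the Hilbert polynomial of $(X,H)$ is
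\begin{equation} \label{eq:RR}
  \chi(X,H^j) = \tfrac{1}{2}(H\cdot H)\,j^2 - \tfrac{1}{2}(K_X \cdot H)\,j + 1 + p_g(X).
\end{equation}
This already accounts for the exception in Theorem \ref{thm:main}.

\begin{lemma} \label{lem:K3}
Let $(X,H)$ be a polarized surface with $p_g(X) \geq 1$. Then $K_X \cdot H \geq 0$, with equality if and only if $\omega_X \cong \OO_X$. The surfaces with $q = 0$ and $\omega_X \cong \OO_X$ form a union of connected components of $\cN_1$.
\end{lemma}

\begin{proof}
By duality, $h^0(\omega_X) = p_g(X)$. A nonzero section of $\omega_X$ vanishes along an effective Weil divisor. Either this divisor has positive degree, or it is zero and the section trivializes the reflexive sheaf $\omega_X$. In the second case $p_g(X) = 1$. The last assertion follows because $K_X \cdot H$ is constant in a connected polarized family, by \eqref{eq:RR}.
\end{proof}

The next proposition explains the role of the hypothesis $q = 0$. It is not used later.

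\begin{proposition} \label{prop:irregular}
Let $k = \CC$. The irregularity is constant in every flat projective family of normal surfaces with connected base. Under the equivalence relation generated by such families, the surfaces with $q = 2$ and $p_g = 1$ fall into infinitely many classes.
\end{proposition}

\begin{proof}
We show that both $q(X)$ and the image of the cup product $\bigwedge^4 H^1(X,\ZZ) \to H^4(X,\ZZ) = \ZZ$ are invariants. It is enough to treat a family $\cX$ over a small disc. We may assume that $\cX$ retracts onto the central fiber $X_0$, is a fiber bundle over the punctured disc, and has a section through the smooth loci of the fibers.

The group $\pi_1(\cX - X_0)$ is generated by $\pi_1(X_t)$ and a loop in the section, and it surjects onto $\pi_1(\cX)$ because $\cX$ is normal. So $\pi_1(X_t) \to \pi_1(X_0)$ is surjective, and $H^1(X_0,\ZZ) \to H^1(X_t,\ZZ)$ is injective with torsion-free cokernel. A normal projective variety has $b_1 = 2q$, since its $\mathrm{Pic}^0$ is compact. Hence $q(X_0) \leq q(X_t)$, and semicontinuity gives equality. The specialization map is therefore bijective on $H^1$. It is also bijective on $H^4$, since the class of the section restricts to a generator on each fiber.

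Now let $A = C_1 \times C_2$ be a product of elliptic curves and let $N = \OO(x) \boxtimes \eta$, where $x \in C_1$ and $\eta$ has order $n \geq 2$. Let $X_n \subseteq \Tot(N)$ be the cyclic cover of degree $n$ branched along $n$ distinct fibers of $A \to C_1$. Since $N^{-j}$ has no cohomology for $0 < j < n$, the smooth surface $X_n$ has $q = 2$ and $p_g = 1$. The cover has a point of total ramification, so it is surjective on $\pi_1$, and hence $H^1(A,\ZZ) \cong H^1(X_n,\ZZ)$. The image of the cup product for $X_n$ is thus $n\ZZ$.
\end{proof}

We turn to cones.

\begin{definition}
For an ample line bundle $L$ on a projective variety $C$, let $R(C,L) = \bigoplus_{j \geq 0} H^0(C,L^j)$. The \emph{cone} over $(C,L)$ is
\[
  \Cone(C,L) = \Proj R(C,L)[y], \qquad \deg y = 1.
\]
\end{definition}

The complement of the vertex is $\Tot(L)$. There $\OO(j)$ is the pullback of $L^j$ and $y$ is the tautological section. Near the vertex, $\OO(j)$ is freely generated by $y^j$. So $\OO(1)$ is an ample line bundle and $\OO(j) = \OO(1)^j$. If $C$ is a curve, then $R(C,L)$ is a normal domain of dimension two, so $R(C,L)[y]$ is normal and Cohen--Macaulay of dimension three. Consequently $\Cone(C,L)$ is a normal surface with
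\begin{equation} \label{eq:ACM}
  H^1(\Cone(C,L),\OO(j)) = 0 \quad\text{for all } j.
\end{equation}

It will be more convenient to keep track of $\omega_C \otimes L^{-1}$ than of $L$.

\begin{definition}
A \emph{pair of type} $(g,d,p)$ consists of a curve $C$ of genus $g \geq 2$ and a line bundle $M$ on $C$ of degree $d < g-1$ with $h^0(M) = p$. We associate to it
\[
  L = \omega_C \otimes M^{-1}, \qquad \ell = \deg L = 2g-2-d, \qquad X(C,M) = \Cone(C,L).
\]
We write $\approx$ for the equivalence relation on pairs generated by being fibers of a smooth projective family of curves with a line bundle, over a variety, all of whose fibers are pairs of one type.
\end{definition}

Note that $\ell \geq g$ and $\ell > d$. In particular $H^0(L) \neq 0$.

\begin{lemma} \label{lem:pairs_to_cones}
If $(C,M) \approx (C',M')$, then $(X(C,M),\OO(1)) \sim (X(C',M'),\OO(1))$ through families of cones over curves.
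\end{lemma}

\begin{proof}
For a pair of type $(g,d,p)$ we have $h^1(L) = p$, and $h^1(L^j) = 0$ for $j \geq 2$ because $2\ell \geq 2g$. So $h^0(L^j)$ depends only on $j$ and the type. Given a family of pairs $(f : \mathcal{C} \to S, \mathcal{M})$ over a variety, put $\mathcal{L} = \omega_{\mathcal{C}/S} \otimes \mathcal{M}^{-1}$. By Grauert's theorem, the sheaves $f_*\mathcal{L}^j$ are locally free and commute with base change. Their direct sum $\mathcal{R}$ is a finitely generated algebra, since $\mathcal{L}$ is relatively ample. Then $\Proj_S \mathcal{R}[y]$, with its $\OO(1)$, is the required family.
\end{proof}

\begin{lemma} \label{lem:degenerate} (See \cite[(7.7)]{Pin74})
Let $(X,H)$ be a polarized surface with $H^1(X,H^j) = 0$ for all $j \geq 0$, and let $C \in |H|$ be a curve. Then $(X,H) \sim (\Cone(C,H|_C),\OO(1))$ through a family with no other fibers.
\end{lemma}

\begin{proof}
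Let $R = R(X,H)$ and let $s \in R_1$ be an equation of $C$. The vanishing of $H^1$ gives $R/(s) = R(C,H|_C)$. Consider the divisor $s = ty$ in $\Cone(X,H) \times \bA^1$, polarized by $\OO(1)$. It is flat over $\bA^1$, because $s - ty$ is a nonzerodivisor in $R[y]$ for each value of $t$. Its fiber is $\Proj R = X$ for $t \neq 0$ and $\Proj (R/(s))[y]$ for $t = 0$.
\end{proof}

Applying this lemma to a cone produces a branched cover of its base curve. We will need the following class of covers.

\begin{definition}
Let $A_1,\ldots,A_r$ be line bundles of positive degree on a curve $C$, each having a nonzero section. Let $e_1,\ldots,e_r \geq 2$ be integers invertible in $k$, and let $b_i \in H^0(A_i^{e_i})$ be nonzero. The associated \emph{Kummer cover} $\pi : Z \to C$ is the subscheme of $\Tot(A_1 \oplus \cdots \oplus A_r)$ with equations $z_i^{e_i} = b_i$, where the $z_i$ are the tautological sections.
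\end{definition}

A Kummer cover is finite, flat, and generically \'etale of degree $E = \prod_i e_i$, with
\[
  \pi_*\OO_Z = \bigoplus_{0 \leq j_i < e_i} A_1^{-j_1} \otimes \cdots \otimes A_r^{-j_r}.
\]
It follows that $Z$ is connected, and that for a line bundle $M$ on $C$,
\begin{equation} \label{eq:sections}
  H^0(Z,\pi^*M) = H^0(C,M) \quad\text{if } \deg A_i > \deg M \text{ for all } i.
\end{equation}
If $\sum_i \divisor(b_i)$ is reduced, then $Z$ is smooth, and by Riemann--Hurwitz
\begin{equation} \label{eq:canonical}
  \omega_Z \cong \pi^*\bigl(\omega_C \otimes A_1^{e_1-1} \otimes \cdots \otimes A_r^{e_r - 1}\bigr).
\end{equation}

\begin{definition}
Let $(C,M)$ be a pair and let $E \geq 3$ be invertible in $k$. An \emph{$E$-dilation} of $(C,M)$ is $(Z,\pi^*M)$, where $\pi : Z \to C$ is the Kummer cover $y^E = b$ in $\Tot(L)$ for some $b \in H^0(L^E)$ with reduced divisor.
\end{definition}

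Dilations exist, since $L^E$ has degree at least $2g+1$ and is therefore very ample. By \eqref{eq:sections} and \eqref{eq:canonical}, an $E$-dilation of a pair of type $(g,d,p)$ is a pair of type $(g',Ed,p)$, where $2g'-2 = E^2\ell + Ed$.

\begin{lemma} \label{lem:dilation}
If $(Z,\pi^*M)$ is an $E$-dilation of $(C,M)$, then
\[
  (X(C,M),\OO(E)) \sim (X(Z,\pi^*M),\OO(1))
\]
through a family with no other fibers.
\end{lemma}

\begin{proof}
The divisor $y^E = b$ in $X(C,M)$ misses the vertex, so it is the curve $Z$. By \eqref{eq:canonical}, $\OO(E)|_Z = \pi^*L^E \cong \omega_Z \otimes \pi^*M^{-1}$. By \eqref{eq:ACM}, Lemma \ref{lem:degenerate} applies.
\end{proof}

\medskip

Our next aim is to move between Kummer covers of different shapes. Over $\CC$ there are general irreducibility theorems for Hurwitz spaces, such as \cite{GHS02}. We argue directly so as to include all characteristics, working in an open part of the stack of all finite flat covers (compare \cite{Deo14}).

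Let $\mathfrak{B}_E$ be the affine scheme of commutative, unital algebra structures on $k^E$ \cite{Poo08}. Call an algebra of dimension $E$ \emph{unobstructed} if it defines a smooth point of $\mathfrak{B}_E$; this does not depend on a basis. Local complete intersections are unobstructed, as one can lift their equations. So is $k[x,y]/(x,y)^2$, since its infinitesimal deformations embed in $\bA^2$ and the Hilbert scheme of points of $\bA^2$ is smooth \cite{Fog68}. Products of unobstructed algebras are unobstructed, because idempotents lift.

\begin{definition}
Fix a curve $C$ and an integer $E \geq 2$. Let $\cH_E$ be the stack whose $S$-points are the finite locally free morphisms $Z \to C \times S$ of degree $E$ such that
\begin{enumerate}[(i)]
  \item the fiber over each geometric point of $C \times S$ is unobstructed;
  \item $Z_s \to C_s$ is generically \'etale for each $s \in S$.
\end{enumerate}
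\end{definition}

The stack of all finite locally free covers of degree $E$ is affine and of finite type over the stack of rank $E$ vector bundles on $C$. Conditions (i) and (ii) are open on $S$. Hence $\cH_E$ is an algebraic stack, locally of finite type over $k$. It contains every Kummer cover of degree $E$.

\begin{lemma} \label{lem:smooth}
The stack $\cH_E$ is smooth.
\end{lemma}

\begin{proof}
Let $\Lambda' \to \Lambda$ be a surjection of Artinian local $k$-algebras with residue field $k$, and let $Z \to C_\Lambda$ be a $\Lambda$-point of $\cH_E$. Let $U_0 = C - \{c_1,\ldots,c_r\}$ be the locus over which it is \'etale. For each $i \geq 1$, choose an affine neighborhood $U_i$ of $c_i$ that contains no other $c_j$ and over which $\OO_Z$ is free.

Over $U_i$, the cover is given by a morphism from $(U_i)_\Lambda$ to the smooth locus of $\mathfrak{B}_E$, so it extends to $\Lambda'$. Over any open subset of $U_0$, the cover is \'etale, so it has an extension that is unique up to unique isomorphism. Since $U_i \cap U_j \subseteq U_0$ for $i \neq j$, these extensions glue.
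\end{proof}

We now describe some covers whose normalization is a disjoint union of $E$ copies of $C$. Let $\Gamma$ be a connected graph with vertices $1,\ldots,E$ and edges $\varepsilon_1,\ldots,\varepsilon_\delta$; multiple edges are allowed, but loops are not. Let $S_\Gamma \subseteq C^\delta$ consist of the tuples $(c_1,\ldots,c_\delta)$ such that, for each $c \in C$, the edges $\varepsilon_j$ with $c_j = c$ form a forest with at most two edges in each component. This set is open and contains all tuples of distinct points, so it is irreducible.

Let $D_j \subseteq C \times S_\Gamma$ be the graph of $c_j$, and write $\varepsilon_j = \{\alpha_j,\beta_j\}$. Consider the map
\[
  \OO_{C \times S_\Gamma}^{\oplus E} \longrightarrow \bigoplus_{j=1}^\delta \OO_{D_j}, \qquad (f_1,\ldots,f_E) \longmapsto \bigl((f_{\alpha_j} - f_{\beta_j})|_{D_j}\bigr)_j.
\]
It is surjective by Nakayama's lemma, since the linear forms attached to the edges of a forest are independent. Its target is flat over $S_\Gamma$. So the kernel is flat over $S_\Gamma$ and commutes with base change, and it is therefore a locally free subalgebra of rank $E$. The covers it defines consist of $E$ copies of $C$, glued transversally at points where two or three of them meet. Their fibers are products of $k$, $k[x]/(x^2)$, and $k[x,y]/(x,y)^2$. We thus obtain a morphism $S_\Gamma \to \cH_E$.

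\begin{lemma} \label{lem:graphs}
For fixed $E$ and $\delta$, the images of all the $S_\Gamma$ lie in one connected component of $\cH_E$.
\end{lemma}

\begin{proof}
Suppose $\varepsilon_i = \{\alpha,\beta\}$ and $\varepsilon_j = \{\beta,\gamma\}$ with $\alpha \neq \gamma$. To \emph{slide} $\varepsilon_j$ along $\varepsilon_i$ is to replace it by $\{\alpha,\gamma\}$. The new graph $\Gamma'$ is connected. At a tuple whose only coincidence is $c_i = c_j$, the graphs $\Gamma$ and $\Gamma'$ define the same subalgebra. So the images of $S_\Gamma$ and $S_{\Gamma'}$ meet. Renumbering the edges does not change the image, so it suffices to bring every $\Gamma$ to a normal form by slides.

If some edge misses the vertex $1$, then by connectedness there is such an edge $\{\beta,\gamma\}$ with $\beta$ adjacent to $1$. Sliding turns it into $\{1,\gamma\}$. Repeating this, we may assume that all edges contain $1$. If $\{1,\beta\}$ is a multiple edge and $\beta \neq 2$, slide one copy along $\{2,1\}$ to obtain $\{2,\beta\}$, and slide the result along another copy of $\{1,\beta\}$ to obtain $\{1,2\}$. We end with the star centered at $1$ in which only $\{1,2\}$ may be a multiple edge. This graph is determined by $E$ and $\delta$.
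\end{proof}

\begin{proposition} \label{prop:kummer}
Any two Kummer covers of $C$ with the same degree $E$ and the same arithmetic genus lie in one connected component of $\cH_E$.
\end{proposition}

\begin{proof}
The function $\chi(\OO_Z)$ is locally constant on $\cH_E$ and equals $E\chi(\OO_C) - \delta$ on $S_\Gamma$. By Lemma \ref{lem:graphs}, it is enough to connect each Kummer cover to the image of some $S_\Gamma$.

Choose nonzero sections $a_i \in H^0(A_i)$. Moving each $b_i$ among the nonzero sections of $A_i^{e_i}$, we may assume $b_i = a_i^{e_i}$. The cover is now determined by the divisors $\divisor(a_i)$. Moving these in the symmetric powers of $C$, we may assume that their sum is reduced. The resulting Kummer cover $W$ is connected and is the union of the $E$ sheets $z_i = \zeta_i a_i$, where $\zeta_i^{e_i} = 1$. Let $\xi$ be a singular point of $W$, lying over $c \in C$, and let $J$ be the set of sheets through $\xi$. Exactly one $a_i$ vanishes at $c$, and in a trivialization of $A_i$ it is a local parameter $u$. So the complete local ring of $W$ at $\xi$ is the $k[[u]]$-subalgebra of $k[[u]]^J$ generated by $(\lambda_j u)_{j \in J}$, for distinct constants $\lambda_j$.

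We pull these branches apart over $k[[t]]$. Put $f_j = \lambda_j u + \lambda_j^2 t$, and let $Q_\xi$ be the quotient module of $k[[t,u]]^J$ by the $k[[t,u]]$-subalgebra generated by $(f_j)_{j \in J}$. It is the cokernel of a Vandermonde matrix whose determinant is, up to sign,
\[
  v = \prod_{i<j} (\lambda_i - \lambda_j)\bigl(u + (\lambda_i + \lambda_j)t\bigr).
\]
Since $v \not\equiv 0 \pmod t$, the matrix stays injective modulo $t$, so $Q_\xi$ is flat over $k[[t]]$. Moreover $Q_\xi$ is a module over $k[[t,u]]/(v)$, whose spectrum is a closed subscheme of $C_{k[[t]]}$ finite over $k[[t]]$. We may therefore regard $Q_\xi$ as a coherent sheaf on $C_{k[[t]]}$.

Distinct singular points over the same point of $C$ involve disjoint sets of sheets. Hence the natural map
\[
  \OO_{C_{k[[t]]}}^{\oplus E} \longrightarrow \bigoplus_\xi Q_\xi
\]
is surjective. As before, its kernel is a locally free subalgebra that commutes with base change. Its reduction modulo $t$ is $\OO_W$. By openness of the conditions defining $\cH_E$, we obtain a morphism $\Spec k[[t]] \to \cH_E$ sending the closed point to $W$.

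Over an algebraic closure of $k((t))$, the lines $z = \lambda_j u + \lambda_j^2 t$ have distinct slopes. No three are concurrent, since $t\lambda^2 + u\lambda - z$ has at most two roots $\lambda$. So the geometric generic fiber consists of $E$ copies of $C$ glued at nodes. Its dual graph $\Gamma$ is connected, because sheets that meet in $W$ still meet. It is therefore in the image of a geometric point of $S_\Gamma$.
\end{proof}

\begin{corollary} \label{cor:kummer}
Let $(C,M)$ be a pair of type $(g,d,p)$. Let $\pi_0 : Z_0 \to C$ and $\pi_1 : Z_1 \to C$ be smooth Kummer covers of the same degree and genus, both constructed from line bundles of degree greater than $d$. Then $(Z_0,\pi_0^*M) \approx (Z_1,\pi_1^*M)$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:kummer}, both covers lie in one connected component of $\cH_E$, and by Lemma \ref{lem:smooth} this component is irreducible. Let $\mathcal{U}$ be its open substack on which $Z$ is smooth and connected and $h^0(\pi^*M) \leq p$. It contains both covers by \eqref{eq:sections}. On $\mathcal{U}$ we have $h^0(\pi^*M) = p$, since $H^0(C,M)$ injects into $H^0(Z,\pi^*M)$. We also have $Ed < E(g-1) \leq g(Z) - 1$. So the $(Z,\pi^*M)$ are pairs of one type.

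Choose smooth morphisms from two varieties to $\mathcal{U}$ whose images contain $Z_0$ and $Z_1$, respectively. The images are open and nonempty, so they have a $k$-point in common. The two resulting families form the required chain.
\end{proof}

\section{Connectedness}

We first show that any two pairs of the same type are joined, if necessary after a dilation. Our source of irreducible families is the following.

\begin{lemma} \label{lem:universal}
Fix integers $g \geq 2$, $r \geq 1$, and $a$. There is a variety carrying a smooth projective family of genus $g$ curves, with $r$ sections and a line bundle of relative degree $a$, in which every such datum $(C,x_1,\ldots,x_r,N)$ occurs as a fiber.
\end{lemma}

\begin{proof}
The Hilbert scheme of tricanonically embedded smooth curves of genus $g$ is smooth and irreducible in every characteristic \cite{DM69}. So is the $(r+g)$-th fiber power of its universal curve. Over this fiber power we have sections $x_1,\ldots,x_r,y_1,\ldots,y_g$. Take $N = \OO(y_1 + \cdots + y_g + (a-g)x_1)$. Every line bundle of degree $a$ has this form, because every line bundle of degree $g$ has a nonzero section.
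\end{proof}

Until the end of the proof of Proposition \ref{prop:standard}, fix a type $(g,d,p)$ of some pair, with $d \geq 1$ and $p \geq 1$. Then $d \geq p$, since a line bundle of degree $d \geq 1$ on a curve of positive genus has at most $d$ independent sections. Fix also an integer $e \geq 2g+1$ that is invertible in $k$, and put
\[
  E = e^{p+1}, \qquad \nu = (1 + e + \cdots + e^p)\,\ell - p(d+1).
\]
As $\ell \geq d+1$, we have $\nu \geq \ell > d$. The number $\nu$ is chosen so that
\begin{equation} \label{eq:nu}
  (e-1)\bigl(\nu + p(d+1)\bigr) = (E-1)\,\ell.
\end{equation}

\begin{definition} \label{def:standard}
Let $C$ be a curve of genus $g$ with points $x_1,\ldots,x_p$ and a line bundle $N$ of degree $d-p$. Put $V = \OO_C^{\oplus p} \oplus N$ and let $\rho : P = \PP(V) \to C$ be the projection. The summands of $V$ give homogeneous coordinates
\[
  u_1,\ldots,u_p \in H^0(P,\OO(1)), \qquad w \in H^0(P,\OO(1) \otimes \rho^*N^{-1}).
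\]
Define line bundles on $P$ by
\[
  \cA_0 = \rho^*\OO(\nu x_1), \qquad \cA_i = \OO(1) \otimes \rho^*\OO(x_i) \quad (1 \leq i \leq p).
\]
Given sections $G_i \in H^0(P,\cA_i^e)$ for $0 \leq i \leq p$, let $Z \subseteq \Tot(\cA_0)$ be the subscheme
\[
  z_0^e = G_0, \qquad G_1 = \cdots = G_p = 0.
\]
We call $(Z,\OO(1)|_Z)$ \emph{standard} if $Z$ is a smooth connected curve and $u_1,\ldots,u_p$ restrict to a basis of $H^0(Z,\OO(1))$.
\end{definition}

The point of this definition is that $C$, the $x_i$, and $N$ are subject to no Brill--Noether condition.

\begin{lemma} \label{lem:standard_irreducible}
The standard $(Z,\OO(1)|_Z)$, if any exist, are exactly the fibers of one smooth projective family of curves with a line bundle over a variety.
\end{lemma}

\begin{proof}
Let $S$ be the variety of Lemma \ref{lem:universal} with $r = p$ and $a = d-p$. Since $\deg N \geq 0$, each $\rho_*\cA_i^e$ is a direct sum of line bundles of degree at least $e > 2g-2$. So $h^0(P,\cA_i^e)$ is constant on $S$, and the tuples $(G_0,\ldots,G_p)$ form a vector bundle $T \to S$. In particular $T$ is a variety. The universal subscheme $Z$ is finite over the universal $P$, hence projective over $T$.

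It remains to see that being standard is an open condition on $T$. Each $Z$ is cut out by $p+1$ equations in a smooth variety of dimension $p+2$. By the Jacobian criterion, the family is smooth of relative dimension one along any fiber that is a smooth curve. By properness, it is then smooth over a neighborhood of the corresponding point of $T$. In a smooth proper family, connectedness of the fibers, the inequality $h^0(\OO(1)) \leq p$, and the linear independence of $u_1,\ldots,u_p$ are all open conditions.
\end{proof}

\begin{proposition} \label{prop:standard}
Let $(C,M)$ be a pair of type $(g,d,p)$. Every $E$-dilation of $(C,M)$ is related by $\approx$ to a standard pair.
\end{proposition}

\begin{proof}
We begin by realizing $C$ as a complete intersection in a bundle $P$ as in Definition \ref{def:standard}. Choose distinct points $x_1,\ldots,x_p$ imposing independent conditions on $H^0(M)$, and put $N = M(-x_1 - \cdots - x_p)$. Then $H^0(N) = 0$. For each $i$ there is a nonzero section $s_i$ of $N(x_i)$, and it does not vanish at $x_i$ because $H^0(N) = 0$. Let $\tau_i$ be the canonical section of $\OO(x_i)$, and define
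\[
  \sigma_i = \tau_i u_i - s_i w \in H^0(P,\cA_i) \qquad (1 \leq i \leq p).
\]
These linear forms are independent on every fiber of $\rho$. This is clear where all the $\tau_i$ are nonzero. Over $x_j$, the form $\sigma_j$ is a nonzero multiple of $w$, while $\sigma_i$ has nonzero coefficient on $u_i$ for $i \neq j$.

The $\sigma_i$ therefore define a subbundle $\bigoplus_i \OO(-x_i)$ of $V$. Taking determinants identifies the quotient with $M$, so we have an exact sequence
\begin{equation} \label{eq:resolution}
  0 \longrightarrow \bigoplus_{i=1}^p \OO(-x_i) \longrightarrow V \longrightarrow M \longrightarrow 0.
\end{equation}
The common zero scheme of the $\sigma_i$ is the section of $\rho$ given by this quotient. We identify it with $C$, so that $\OO(1)|_C = M$. Since $H^0(\OO(-x_i)) = 0$, the restrictions of $u_1,\ldots,u_p$ to $C$ are independent, hence a basis of $H^0(M)$. Put $A_i = \cA_i|_C$. Then $A_0 = \OO(\nu x_1)$ and $A_i = M(x_i)$ for $i \geq 1$. All of these have nonzero sections and degree greater than $d$.

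We claim that each restriction map $H^0(P,\cA_i^e) \to H^0(C,A_i^e)$ is surjective. This is clear for $i = 0$. For $i \geq 1$, the map is induced by the surjection $\Sym^e(V)(ex_i) \to M^e(ex_i)$. By \eqref{eq:resolution}, the kernel of that surjection is a quotient of
\[
  \bigoplus_{j=1}^p \Sym^{e-1}(V)(ex_i - x_j).
\]
This is a direct sum of line bundles of degree at least $e - 1 \geq 2g$. As $H^1$ is right exact on a curve, the kernel has no $H^1$, which proves the claim.

Each $A_i^e$ has degree at least $2g+1$, so it is very ample. We may thus choose $b_i \in H^0(A_i^e)$ for $0 \leq i \leq p$ with $\sum_i \divisor(b_i)$ reduced, and lift them to $B_i \in H^0(P,\cA_i^e)$. Define $\cZ \subseteq \Tot(\cA_0 \oplus \cdots \oplus \cA_p) \times \bA^1$ by the equations
\begin{equation} \label{eq:family}
  z_i^e = B_i \quad (0 \leq i \leq p), \qquad \sigma_i = t z_i \quad (1 \leq i \leq p).
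\end{equation}
It is finite over $P \times \bA^1$, hence projective over $\bA^1$. Write $Z_t$ for its fibers.

The fiber $Z_0$ is the smooth Kummer cover $\pi : Z_0 \to C$ with equations $z_i^e = b_i$, and $\OO(1)|_{Z_0} = \pi^*M$. Its degree is $E$. By \eqref{eq:canonical} and \eqref{eq:nu}, its genus is that of an $E$-dilation of $(C,M)$. Corollary \ref{cor:kummer} now shows that $(Z_0,\OO(1))$ is related by $\approx$ to every such dilation.

Finally, we move $t$. There are $2p+1$ equations in \eqref{eq:family}, and the ambient space is smooth of relative dimension $2p+2$ over $\bA^1$. By \eqref{eq:sections}, the sections $u_1,\ldots,u_p$ are a basis of $H^0(Z_0,\OO(1))$. As in the proof of Lemma \ref{lem:standard_irreducible}, there is an open neighborhood of $0$ over which $\cZ$ is a smooth family of curves and the $u_i$ remain a basis. For $t$ in this neighborhood, $(Z_t,\OO(1)) \approx (Z_0,\OO(1))$. If $t \neq 0$, we may eliminate $z_i = \sigma_i/t$ for $i \geq 1$. This presents $Z_t$ as the subscheme of $\Tot(\cA_0)$ given by
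\[
  z_0^e = B_0, \qquad \sigma_i^e - t^e B_i = 0 \quad (1 \leq i \leq p).
\]
Hence $(Z_t,\OO(1))$ is standard.
\end{proof}

\begin{corollary} \label{cor:cones}
If $(C,M)$ and $(C',M')$ are any two pairs of the same type $(g,d,p)$, then for some $E \geq 1$,
\[
  (X(C,M),\OO(E)) \sim (X(C',M'),\OO(E))
\]
through families of cones over curves.
\end{corollary}

\begin{proof}
If $p = 0$, both pairs occur over the open subset where $h^0 = 0$ in the variety of Lemma \ref{lem:universal} with $a = d$. If $p \geq 1$ and $d \leq 0$, then $M$ and $M'$ are trivial, and we may equip the family of curves in that lemma with the trivial line bundle. In both cases $(C,M) \approx (C',M')$, and Lemma \ref{lem:pairs_to_cones} gives the result with $E = 1$.

In the remaining case, take $E = e^{p+1}$ as above. By Proposition \ref{prop:standard} and Lemma \ref{lem:standard_irreducible}, the $E$-dilations of the two pairs are related by $\approx$. We conclude by Lemmas \ref{lem:pairs_to_cones} and \ref{lem:dilation}.
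\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polarized}]
By \eqref{eq:RR}, the two polarized surfaces have the same values of $H \cdot H$, $K_X \cdot H$, and $p_g$. Choose $m$ with $m(H \cdot H) > |K_X \cdot H|$ and so large that, on both surfaces, the $m$-th power of the polarization is very ample and its positive powers have no higher cohomology.

By Bertini's theorem, a general $C \in |H^m|$ is a curve contained in the smooth locus of $X$. Put $L = H^m|_C$ and $M = \omega_X|_C$, so that $\omega_C = L \otimes M$. Their degrees are $\ell = m^2(H \cdot H)$ and $d = m(K_X \cdot H)$. Since $\ell > |d|$ and $2g-2 = \ell + d$, we have $g \geq 2$ and $d < g-1$. The sequence $0 \to \OO_X \to H^m \to L \to 0$ gives
\[
  h^0(M) = h^1(L) = h^2(\OO_X) = p_g(X).
\]
So $(C,M)$ is a pair whose type depends only on $m$ and the Hilbert polynomial. The same construction on $X'$ gives a pair $(C',M')$ of the same type. By Lemma \ref{lem:degenerate} and Corollary \ref{cor:cones}, for some $E$,
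\[
  (X,H^{mE}) \sim (X(C,M),\OO(E)) \sim (X(C',M'),\OO(E)) \sim (X',H'^{mE}).
\]
All fibers of the families involved are $X$, $X'$, or cones over curves.
\end{proof}

\begin{remark}
The chain consists of finitely many families of finite type. After replacing $n$ by a multiple, all its polarizations are very ample without higher cohomology. Choosing bases of sections then maps the chain to the Hilbert scheme of $\PP^N$, where $N + 1 = \chi(H^n)$. As $\mathrm{GL}_{N+1}$ is connected, the images of $X$ and $X'$ under $|H^n|$ and $|H'^n|$ lie in one connected component of the open locus of normal surfaces.
\end{remark}

To forget the polarization, we need surfaces on which every possible Hilbert polynomial occurs up to scaling.

\begin{lemma} \label{lem:test}
For each $p \geq 0$ there is a smooth surface $Y_p$ in $\cN_p$, with nontrivial canonical bundle, that has the following property. Let $a > 0$ and $\kappa$ be rational numbers, with $\kappa > 0$ if $p \geq 1$. Then there is an ample $\QQ$-divisor $D$ on $Y_p$ with
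\[
  D \cdot D = a, \qquad K_{Y_p} \cdot D = \kappa.
\]
There is also a smooth surface $Y'_1$ in $\cN_1$, with trivial canonical bundle, that has this property for $\kappa = 0$ and every rational $a > 0$.
\end{lemma}

\begin{proof}
Let $Y'_p \subseteq \PP^1 \times \PP^2$ be a smooth hypersurface of bidegree $(p+1,3)$. By the K\"unneth formula, it has $q = 0$ and $p_g = p$. Its canonical class is $(p-1)F$, where $F$ is a fiber over $\PP^1$. For $p = 0$, we take it to be the total space of a pencil of cubics with nine distinct base points, that is, the blowup of $\PP^2$ at those points.

Choose a very ample divisor $B$ on $Y'_p$ with $B \cdot (B + K_{Y'_p}) > 0$. Let $Y_p$ be the blowup of $Y'_p$ at the intersection of two smooth transverse members of $|B|$, and write $K = K_{Y_p}$. On $Y_p$ we have the following nonzero, effective, nef classes of square zero:
\begin{enumerate}[(i)]
  \item the pullback of $F$, again denoted $F$, with $K \cdot F = 0$;
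  \item the fiber class $F_+$ of the blown-up pencil, with $K \cdot F_+ = B \cdot (B + K_{Y'_p}) > 0$;
  \item if $p = 0$, the fiber class $F_-$ of the pencil of lines through one of the nine points, with $K \cdot F_- = -2$.
\end{enumerate}
In particular $K$ is nontrivial.

Fix an ample divisor $D_0$ on $Y_p$. For a small rational $\epsilon > 0$, put $r = \kappa - \epsilon K \cdot D_0$ and
\[
  D_\epsilon = \epsilon D_0 + \frac{r}{K \cdot F_\pm}\, F_\pm,
\]
using $F_+$ if $r \geq 0$ and $F_-$ if $r < 0$. For small $\epsilon$, the second case arises only if $p = 0$. The coefficient of $F_\pm$ is nonnegative and stays bounded as $\epsilon \to 0$. So $D_\epsilon$ is ample, $K \cdot D_\epsilon = \kappa$, and $D_\epsilon \cdot D_\epsilon \to 0$. Choose $\epsilon$ with $D_\epsilon \cdot D_\epsilon < a$. Then
\[
  D = D_\epsilon + \frac{a - D_\epsilon \cdot D_\epsilon}{2\, D_\epsilon \cdot F}\, F
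\]
has the required properties. On $Y'_1$, the same formula works with $D_\epsilon$ a small multiple of any ample divisor.
\end{proof}

\bigskip

It remains to assemble the proof of Theorem \ref{thm:main}.

\begin{proof}
Let $X$ be a surface in $\cN_p$ and let $H$ be an ample line bundle on it. Put $Y = Y'_1$ if $\omega_X \cong \OO_X$, and $Y = Y_p$ otherwise. By Lemma \ref{lem:K3}, the numbers $a = H \cdot H$ and $\kappa = K_X \cdot H$ satisfy the hypotheses of Lemma \ref{lem:test} for $Y$. Let $D$ be the resulting ample $\QQ$-divisor, and choose $m \geq 1$ such that $mD$ is integral. By \eqref{eq:RR}, the polarized surfaces $(X,H^m)$ and $(Y,\OO_Y(mD))$ have the same Hilbert polynomial. By Theorem \ref{thm:polarized}, $X$ and $Y$ lie in one connected component of $\cN_p$.

If $p \neq 1$, then $\omega_X$ is never trivial, so every surface in $\cN_p$ is in the component of $Y_p$. If $p = 1$, every surface is in the component of $Y'_1$ or of $Y_1$, according to whether its canonical sheaf is trivial. These two components are distinct by Lemma \ref{lem:K3}.
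\end{proof}

\end{document}
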